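\documentclass[11pt,twoside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{alem}{Lemma}
\renewcommand{\thealem}{A.\arabic{alem}}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\renewcommand{\div}{\operatorname{div}}
\def\d{\partial}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\newcommand{\with}{\quad\hbox{with}\quad}
\newcommand{\andf}{\quad\hbox{and}\quad}

\begin{document}

\title[Global existence versus gravitational collapse]{Global existence versus gravitational collapse for the Euler--Poisson system above the Chandrasekhar mass}
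\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We consider the gravitational Euler--Poisson system with adiabatic exponent $4/3$, for stars whose mass is slightly above the Chandrasekhar mass. We prove that the collapsing solutions of Goldreich and Weber are unstable in a strong sense: an arbitrarily small radial sound wave stops the collapse and makes the star bounce, with no loss of regularity. If the energy is nonnegative, the perturbed solution is global. We also prove, with no symmetry assumption, that the Goldreich--Weber stars are the only classical solutions in this range of masses that collapse while their maximal density remains comparable to the inverse cube of their diameter.
\end{abstract}
\maketitle

\section{Introduction}

In the core of a massive star, the pressure is mostly due to relativistic degenerate electrons, and is nearly proportional to the power $4/3$ of the density \cite{Ch}. In suitable units, the density $\vr$, the velocity $u$ and the gravitational potential $\phi$ then obey the following Euler--Poisson system in $\R^3$:
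$$
\left\{\begin{array}{l}
\d_t\vr+\div(\vr u)=0,\\[1ex]
\d_t(\vr u)+\div(\vr u\otimes u)+\nabla P(\vr)=-\vr\nabla\phi\with P(\vr)=\frac14\vr^{4/3},\\[1ex]
\Delta\phi=\vr,\qquad \phi\to0\ \hbox{ as }\ |x|\to\infty.
\end{array}\right.\leqno(EP)
$$
The star is surrounded by vacuum. For the local theory of this free boundary problem, see \cite{CS,JM,GL,Ma15}.

For this exponent, the internal and gravitational energies have the same scaling, and their competition is decided by the mass. Below the Chandrasekhar mass $M_*$, the conservation of energy forbids concentration. For masses a little above $M_*$, Goldreich and Weber \cite{GW} found explicit solutions that keep their shape and shrink to a point in finite time (see also \cite{Ma92,FL}). These have become the basic model for the collapse of a supernova core. Recently, Chen and Lin \cite{CL} constructed complete collapse, for masses slightly above $M_*$, with the exact pressure law of white dwarfs. For exponents smaller than $4/3$, collapsing solutions have been obtained in \cite{GHJ,GHJS}, and the isothermal Larson--Penston collapse is stable under radial perturbations \cite{GHJS2}.

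Global existence theorems for smooth solutions rely on expansion. This idea is due to Serre \cite{S} and Grassin \cite{G} for the Euler system. It was extended to the Poisson coupling by Blanc, Danchin, Ducomet and Ne\v{c}asov\'a \cite{BDDN} and, with a physical vacuum, by Had\v{z}i\'c and Jang \cite{HJ19}. In these works, gravity is a small perturbation. The \emph{expanding} Goldreich--Weber stars are also known to be stable, modulo the directions associated with the conservation laws \cite{HJ18,HJL}.

\smallbreak
The present paper is concerned with what happens near the \emph{collapsing} Goldreich--Weber stars. At the linear level, their perturbations oscillate, with a relative amplitude that only grows like the power $-1/4$ of the radius, and the collapse was deemed essentially stable in \cite{GW}. To our knowledge, the nonlinear outcome had not been determined. We show that, for masses close to $M_*$, this slow growth is enough to remove the singularity. The waves are amplified until their pressure reverses the motion, no shock is formed, and the star expands again. This gives global smooth solutions of supercritical mass with \emph{contracting} data, along which the density is multiplied by an arbitrarily large factor. We complement this by a uniqueness theorem for collapse, without symmetry.

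\bigbreak
Our results are stated in the next section. Section \ref{s:est} introduces rescaled variables and contains the Sobolev estimates. Global existence is proved in Section \ref{s:ex} and uniqueness in Section \ref{s:un}. Four technical lemmas are postponed to the appendix.

\medbreak
We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if $A\lesssim B\lesssim A$. The ball of radius $r$ centered at the origin is $B_r$, and $\phi_\sigma$ is the potential generated by a density $\sigma$.

\section{Main results}

We call $(\vr,u)$ a \emph{classical solution} of $(EP)$ if $\Omega_t:=\{\vr(t)>0\}$ is a bounded open set of class $C^1$ transported by $u$, the functions $u$ and $\vr^{1/3}$ are $C^1$ in $(t,x)$ up to the boundary, $\vr$ vanishes there, and the fluid equations hold in $\Omega_t$. Such solutions conserve the mass $M$, the momentum and the energy
$$
E:=\frac12\int\vr|u|^2dx+U(\vr)\with U(\vr):=\frac34\int\vr^{4/3}dx-\frac12\int|\nabla\phi_\vr|^2dx.
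$$

Let us describe the Goldreich--Weber stars. For small $\ka\ge0$, let $w=w_\ka$ be the radial solution of
\begin{equation}\label{eq:w}
\Delta w+w^3=3\ka\ \hbox{ and }\ w>0\ \hbox{ in }B_1,\qquad w(1)=0,\qquad w'(1)<0,
\end{equation}
that continues the Lane--Emden function $w_0$. It is obtained by perturbing the Lane--Emden ODE and rescaling its first zero to $1$, and is a smooth function of $(\ka,|y|^2)$. We set
$$
\sigma_\ka:=w_\ka^3\,1_{B_1},\qquad M_\ka:=\int\sigma_\ka\,dy,\qquad I_\ka:=\int|y|^2\sigma_\ka\,dy,\qquad M_*:=M_0.
$$
Then $\nabla P(\sigma_\ka)+\sigma_\ka\nabla\phi_{\sigma_\ka}=\ka\sigma_\ka y$, so that
\begin{equation}\label{eq:GW}
\vr=\la^{-3}\sigma_\ka\Bigl(\frac x\la\Bigr),\quad u=\frac{\dot\la}\la\,x\with\ddot\la=-\frac\ka{\la^2}
\end{equation}
is a solution of $(EP)$. It collapses in finite time whenever $\dot\la(0)<0$. Multiplying the equation of $\sigma_\ka$ by $y$ gives $U(\sigma_\ka)=-\ka I_\ka$. Differentiating this identity at $\ka=0$, where $w_0+\phi_{\sigma_0}=-M_*/4\pi$, we find that $dM_\ka/d\ka=4\pi I_0/M_*>0$. Hence small $\ka>0$ parametrize all masses slightly above $M_*$.

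We shall use the following sharp inequality (see \cite[App. A]{LO} and \cite[Sec. 3]{BCL}): if $\sigma\ge0$ belongs to $L^{4/3}$ and has mass $M$, then
\begin{equation}\label{eq:HLS}
\frac12\int|\nabla\phi_\sigma|^2\le\frac34\Bigl(\frac M{M_*}\Bigr)^{2/3}\int\sigma^{4/3},
\end{equation}
with equality only for multiples of translates and dilates of $\sigma_0$.

\medbreak
Radial solutions of mass $M_\ka$ will be described in Lagrangian coordinates. The particles are labelled by $y\in B_1$, with density $\sigma_\ka$, and have position $\theta(t,a)y$, where $a=|y|$. With $'=\d_a$, the density is $w^3/(\theta^2(\theta+a\theta'))$, and $(EP)$ becomes
$$
\d_t^2\theta+N(\theta)=0,\quad N(\theta):=\frac{\theta^2}{4aw^3}\Bigl(w^4\bigl(\theta^2(\theta+a\theta')\bigr)^{-4/3}\Bigr)'+\Bigl(\ka-\frac{w'}a\Bigr)\frac1{\theta^2}\cdotp\leqno(R)
$$
The stars \eqref{eq:GW} are the solutions that do not depend on $a$.

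Let $\nu$ be the probability measure proportional to $a^4w^3da$ on $(0,1)$. We denote by $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ the scalar product and the norm of $L^2(\nu)$, and set $\Pi z:=z-\langle z,1\rangle$. A function of $a$ may be seen as a function on the unit sphere $\bS^{12}$ of $\R^5\times\R^8$, by letting $a$ be the norm of the first component. We denote by $H^k$ the space of such functions that belong to $H^k(\bS^{12})$, and by $|\cdot|_k$ the norm of $\cH^k:=H^{k+1}\times H^k$. By Lemma \ref{l:hardy}, a function belongs to all the $H^k$ if and only if it is a $C^\infty$ function of $a^2\in[0,1]$, and we then call it \emph{smooth}. Solutions of $(R)$ are always required to satisfy $\theta>0$ and $\theta+a\theta'>0$. For a smooth one, $u$ and $\vr^{1/3}$ are $C^\infty$ up to the boundary, and $\vr^{1/3}$ has a nonzero normal derivative there.

\medbreak
Here is our global existence result. Throughout, $e:=E/I_\ka$.

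\begin{thm}\label{t:bounce}
For every $R\ge1$, there exists $c_R>0$ with the following property. Let $0<\ka\le c_R$, and let $(\theta_0,\theta_1)$ be smooth data for $(R)$ with $\theta_0>0$ and $\|\theta_0\|=1$. Assume that:
\begin{itemize}
\item $\mathbf{(H1)}$ $\langle\theta_0,\theta_1\rangle<0$ and $|e|\le\ka/2$;
\item $\mathbf{(H2)}$ $\ep:=|(\Pi\theta_0,\Pi\theta_1)|_0$ satisfies $0<\ep\le c_R\sqrt\ka$ and $|(\Pi\theta_0,\Pi\theta_1)|_{22}\le R\ep$.
\end{itemize}
Then $(R)$ has a unique smooth solution on an interval $[0,t_1]$ such that its mean radius $\la(t):=\|\theta(t)\|$ satisfies
$$
\min_{[0,t_1]}\la\approx\ep^4/\ka^2,\qquad \la(t_1)=1\andf\dot\la(t_1)>0.
$$
If $e\ge0$, this solution exists and is smooth for all $t\in\R$. Moreover, $\|\vr(t)\|_{L^\infty}\approx\la(t)^{-3}$ and, as $|t|\to\infty$,
$$
\la(t)\sim\sqrt{2e}\,|t|\ \hbox{ if }e>0,\qquad\la(t)\sim(9\ka t^2/2)^{1/3}\ \hbox{ if }e=0.
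$$
\end{thm}

\begin{rem}
The normalization $\|\theta_0\|=1$ is achieved by the scaling $\theta\mapsto\ell^{-1}\theta(\ell^{3/2}\cdot)$, which changes $e$ into $\ell e$. Hence any collapsing star \eqref{eq:GW} with $\ka>0$ satisfies $\mathbf{(H1)}$ near its collapse time. It is only excluded because it has $\ep=0$. The last condition in $\mathbf{(H2)}$ does not involve the amplitude. Any fixed smooth perturbation that really depends on $a$ is thus allowed, with any small amplitude, once the mass is close enough to $M_*$.
\end{rem}

Letting $\ep$ tend to $0$ \emph{at fixed mass}, we obtain the instability of the collapse. We also identify the continuation past the singularity that these smooth solutions select: it is an elastic bounce.

\begin{thm}\label{t:instab}
Let $\ka>0$ be small enough. Consider a star \eqref{eq:GW} whose radius $\bar\la$ is positive on $[0,T)$ and vanishes at $T$, and set $\bar\la(T+t):=\bar\la(T-t)$. There exist smooth solutions $\theta^\ep$ of $(R)$ on $[0,2T]$, with the same mass and energy as that star, such that, as $\ep\to0$:
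\begin{itemize}
\item their initial data converge to $(\bar\la(0),\dot{\bar\la}(0))$ in $C^\infty$;
\item $(\theta^\ep,\d_t\theta^\ep)(t)\to(\bar\la,\dot{\bar\la})(t)$ in $\cH^{22}$ for every $t\in[0,2T]\setminus\{T\}$.
\end{itemize}
If the energy is nonnegative, these solutions are global.
\end{thm}

Our last result says that a star in this range of masses has no other way to collapse as a whole. It requires neither symmetry, nor closeness to \eqref{eq:GW}, nor a rate of collapse.

\begin{thm}\label{t:unique}
There exists $M^*>M_*$ with the following property. Let $(\vr,u)$ be a classical solution of $(EP)$ on a finite interval $[0,T)$, with mass $M\le M^*$. Assume that
\begin{equation}\label{eq:whole}
\limsup_{t\to T}\|\vr(t)\|_{L^\infty}=\infty\andf\sup_{t<T}\|\vr(t)\|_{L^\infty}(\operatorname{diam}\Omega_t)^3<\infty.
\end{equation}
Then, up to a Galilean change of frame, $(\vr,u)$ is one of the stars \eqref{eq:GW} on the whole interval $[0,T)$.
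\end{thm}

\begin{rem}
The mass $M^*$ does not depend on the bound in \eqref{eq:whole}. Our results leave open the case of large masses, the collapse of a core at a much smaller scale than the star, and the long time behavior of the bouncing solutions with negative energy.
\end{rem}

These statements may be compared with the uniqueness of minimal mass blow-up \cite{Me} and the instability of the Bourgain--Wang solutions \cite{MRS} for the mass-critical Schr\"odinger equation. Here, uniqueness persists on a whole interval of supercritical masses.

\medbreak
Let us explain the mechanism. In a star of radius $\la$, the frequencies of sound waves are of order $\la^{-3/2}$. Their action is an adiabatic invariant, so their energy is proportional to $\la^{-3/2}$, too. One thus expects that
$$
\frac12\dot\la^2-\frac\ka\la+\frac{h_0}{\la^{3/2}}\simeq e\with h_0\approx\ep^2,
$$
which forces a bounce. The difficulty is to show that the solution is still smooth by then. However small $\ep$ is, the waves reach an amplitude of order $\sqrt\ka$ and keep it for about $1/\sqrt\ka$ periods. This is precisely the time scale on which quadratic terms may create a shock, so that energy estimates alone do not suffice. We average the cubic terms of these estimates, in the spirit of Schochet \cite{Sc}. The key point is that the high frequencies of the star behave like a multiple of $n+11/4$, so that three of them never resonate.

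The rescaled variables and the monotonicity formula that we use are those of Sundman and McGehee for total collisions in celestial mechanics \cite{McG}. The interpretation of the center and of the boundary as origins of higher dimensional spaces, and the cancellation \eqref{eq:cancel}, go back to Makino \cite{Ma15}. For Theorem \ref{t:unique}, we get strong compactness from McCann's displacement convexity \cite{McC}.

\section{Estimates in Sobolev spaces}\label{s:est}

In this section and the next one, constants are uniform for small $\ka\ge0$.

\subsection{Rescaled variables}\label{ss:resc}

Consider a classical solution of mass $M_\ka$, not necessarily radial, with center of mass fixed at the origin. We view the particle positions $\eta(t)$ as an element of the $L^2$ space of the mass measure divided by $I_\ka$. Its norm is still denoted by $\|\cdot\|$, since $\|\eta\|=\|\theta\|$ in the radial case. Set
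$$
\la:=\|\eta\|,\quad\Xi:=\eta/\la,\quad\sigma:=\la^3\vr(t,\la\,\cdot),\quad ds:=\la^{-3/2}dt,\quad b:=\la^{1/2}\dot\la.
$$
Dots and subscripts $s$ denote derivatives in $t$ and $s$, respectively. Newton's law $\ddot\eta=-\nabla(\vr^{1/3}+\phi)\circ\eta$ becomes
\begin{equation}\label{eq:Xi}
\Xi_{ss}+\frac b2\,\Xi_s+\nabla(\sigma^{1/3}+\phi_\sigma)\circ\Xi=\mu\,\Xi\with\mu:=-\la^2\ddot\la=\frac{b^2}2-b_s.
\end{equation}
We introduce the rescaled kinetic and total energies of the deformation,
$$
K:=\frac12\|\Xi_s\|^2\andf h:=K+\frac{U(\sigma)-U(\sigma_\ka)}{I_\ka}\cdotp
$$
As $\|\Xi\|=1$, the scalar product of \eqref{eq:Xi} with $\Xi$ gives $\mu=-2K-U(\sigma)/I_\ka$. Combining this with the conservation of energy, we get
\begin{equation}\label{eq:en}
\frac{b^2}2+h=\ka+e\la,\qquad\mu=\ka-h-K,
\end{equation}
and therefore
\begin{equation}\label{eq:ode}
\la_s=b\la,\qquad b_s=K+e\la,\qquad h_s=-bK.
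\end{equation}

\subsection{Sobolev estimates for Equation $(R)$}

Let $D:=a^{-1}\d_a$ and
\begin{equation}\label{eq:L}
Lz:=-\frac{(a^4w^4z')'}{3a^4w^3}=-\frac13\bigl(a^2wD^2z+5wDz+4a^2Dw\,Dz\bigr).
\end{equation}
Write $w=(1-a^2)\tilde w$, with $\tilde w$ smooth and positive. On $\bS^{12}$, the volume is proportional to $a^4(1-a^2)^3da$, and $|\nabla z|^2=(1-a^2)(z')^2$. Hence $L=-\frac13\tilde w^{-3}\div(\tilde w^4\nabla\cdot)$ is a smooth elliptic operator, self-adjoint in $L^2(\nu)$, whose kernel consists of the constants. Note also that $a^2wD=\tilde w\,\nabla(a^2/2)\cdot\nabla$ is a smooth vector field, whereas $D$ alone costs two derivatives (Lemma \ref{l:hardy}).

Set $p:=D\theta/\theta$, $q:=a^2p$ and $J:=1+q$. Expanding $N$ gives
$$
\theta^2N(\theta)=\ka+(J^{-4/3}-1)Dw-wpJ^{-4/3}-\tfrac13wJ^{-7/3}Dq,
$$
and eliminating $D^2\theta$ by means of \eqref{eq:L} leads to
\begin{equation}\label{eq:N}
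\theta^2N(\theta)=\ka+J^{-7/3}\Bigl(\frac{L\theta}\theta-\frac23a^2wp^2\Bigr)+\Bigl(J^{-4/3}-1+\frac43qJ^{-7/3}\Bigr)Dw.
\end{equation}
Consequently,
$$
N(\theta)=\ka+(L-2\ka)(\theta-1)+G(a^2,F)\with F:=(\theta-1,D\theta,L\theta),
$$
where $G$ is smooth and vanishes to second order at $F=0$. We have
$$
1+\d_{F_3}G=g:=\theta^{-3}J^{-7/3}.
$$
Up to a multiple of $a^2w$, the derivative of the right-hand side of \eqref{eq:N} with respect to $p$ is
$$
-\frac73a^2J^{-10/3}\Bigl(\frac{L\theta}\theta+\frac43q\,Dw\Bigr)=\frac79a^2wJ^{-10/3}\,\frac{a^2D^2\theta+5D\theta}\theta\cdotp
$$
Hence, for some smooth function $c$ that vanishes when $\theta$ is constant,
\begin{equation}\label{eq:cancel}
\d_{F_2}G(a^2,F)=a^2w\,c(a^2,\theta,D\theta,D^2\theta).
\end{equation}

\begin{lem}\label{l:com}
For even $k\ge20$, we have $L^{k/2}N(\theta)=(gL-2\ka)L^{k/2}\theta+\cR_k(\theta)$ with
$$
\|\cR_k(\theta)\|\le C\|\theta-1\|_{H^{k/2+9}}\|\theta-1\|_{H^{k+1}},
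$$
where $C$ depends on $k$ and on bounds for $\|\theta\|_{H^{k/2+9}}$, $1/\theta$ and $1/J$. The map $(\ka,\theta)\mapsto\cR_k(\theta)$ is smooth from a neighborhood of $(0,1)$ in $\R_+\times H^{k+1}$ to $L^2$.
\end{lem}

\begin{proof}
By the chain rule on $\bS^{12}$, the difference $L^{k/2}G(a^2,F)-\sum_i\d_{F_i}G\,L^{k/2}F_i$ is a sum of products of a smooth function of $F$ and of the point by derivatives of $F$. These derivatives have order at most $k-1$ and total order at most $k$, and each product is at least quadratic in $F$. At most one factor has order larger than $k/2$. We bound the factor of highest order in $L^2$ and the others in $L^\infty$, using $H^7\subset L^\infty$ and $\|F\|_{H^j}\lesssim\|\theta-1\|_{H^{j+2}}$.

The term $i=1$ is bounded in the same way, and the term $i=3$ is $(g-1)L^{k/2+1}\theta$. For $i=2$, we use \eqref{eq:cancel} and
$$
a^2w\,L^{k/2}D\theta=L^{k/2}(a^2wD\theta)-[L^{k/2},a^2w]D\theta.
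$$
Both terms are bounded in $L^2$ by $C\|\theta-1\|_{H^{k+1}}$, since $a^2wD$ has order $1$ and the commutator has order $k-1$. Smoothness follows from this description of $\cR_k$.
\end{proof}

\begin{prop}\label{p:loc}
Smooth data with $\theta>0$ and $J>0$ generate a unique maximal smooth solution of $(R)$. It can be continued as long as $|(\theta,\dot\theta)|_{20}$, $1/\theta$ and $1/J$ remain bounded.
\end{prop}

\begin{proof}
For any $Z$ and $Y$, we have
\begin{equation}\label{eq:ibp}
\langle gLZ,Y\rangle=\frac13\int w\,(gZ'Y'+g'Z'Y)\,d\nu.
\end{equation}
With $Z=L^{k/2}\theta$, Lemma \ref{l:com} thus shows that the time derivative of
$$
1+\|\theta\|^2+\|\dot\theta\|^2+\|\dot Z\|^2+\frac13\int gw(Z')^2d\nu
$$
is bounded by a multiple of this quantity. The factor only depends on $k$ and on bounds for $1/\theta$, $1/J$ and $|(\theta,\dot\theta)|_{\max(20,k-2)}$. The same holds for the Galerkin approximations built on the eigenfunctions of $L$, since the spectral projectors commute with $L$ and disappear in the scalar product with $\dot Z$. The case $k=20$ gives a uniform existence time, and an induction on $k$ gives bounds of all orders on that interval. Existence and the continuation criterion follow by compactness.

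By \eqref{eq:cancel}, the difference $d$ of two solutions satisfies $\ddot d+\bar gLd+c_1a^2wDd+c_2d=0$, with smooth coefficients and $\bar g>0$. Multiplying by $\dot d$ and using \eqref{eq:ibp} yields uniqueness.
\end{proof}

Let us now write a smooth solution as
$$
\theta=\la f\with f=\sqrt{1-\|z\|^2}+z\andf z=\Pi f.
$$
Equation \eqref{eq:Xi} reads $f_{ss}+\frac b2f_s+N(f)=\mu f$. From now on, $g$ and $G$ are evaluated at $f$. Applying $\Pi$ or $L^{k/2}$, and using \eqref{eq:en}, we get for $z$ and $Z:=L^{k/2}z$,
\begin{align}
z_{ss}+\frac b2z_s+(L-3\ka)z&=Q:=-\Pi G-(h+K)z,\label{eq:z}\\
Z_{ss}+\frac b2Z_s+(gL-3\ka)Z&=-\cR_k(f)-(h+K)Z.\label{eq:Z}
\end{align}
Assume that $|(z,z_s)|_{20}$ is small. Then $\|Q\|\lesssim|(z,z_s)|_{20}^2$. The functional $f\mapsto U(\sigma)/I_\ka$ has gradient $N$, and is a constant multiple of
$$
\int_0^1\Bigl(\frac34a^2w^4\bigl(f^2(f+af')\bigr)^{-1/3}-a^4w^3\,\frac{\ka-Dw}f\Bigr)da.
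$$
We expand it at $f=1$, using $N(1)=\ka$, $N'(1)=L-2\ka$ and Hardy's inequality $\int a^2w^3z^2da\lesssim\|z\|_{H^1}^2$. This gives
\begin{equation}\label{eq:h}
2h=\|z_s\|^2+\langle(L-3\ka)z,z\rangle+h_3\with|h_3|\lesssim|(z,z_s)|_{20}\,|(z,z_s)|_0^2.
\end{equation}
In particular, $h\approx|(z,z_s)|_0^2$ for small $\ka$. The same expansion shows that $h\ge K$ as soon as $z$ is small in $H^{21}$.

From \eqref{eq:Z} and \eqref{eq:ibp}, we see that
$$
\cF_k:=\|Z_s\|^2+\frac13\int gw(Z')^2d\nu-3\ka\|Z\|^2\approx|(z,z_s)|_k^2
$$
satisfies, as long as it is small and whatever the size of $b$,
\begin{equation}\label{eq:F}
\Bigl|\frac d{ds}\cF_k+b\|Z_s\|^2\Bigr|\le C_k\cF_k^{3/2}.
\end{equation}
When $b$ is small, we need energies that account exactly for the factor $\la^{-1/4}$. We set
$$
\zeta:=z_s+\frac b4z,\qquad X:=(z,\zeta),\qquad Y:=L^{k/2}\zeta,\qquad V:=\frac{25}8\ka+\frac38e\la,
$$
and define
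$$
\begin{aligned}
\cE_0&:=\|\zeta\|^2+\langle(L-V)z,z\rangle+h_3,\\
\cE_k&:=\|Y\|^2+\frac13\int gw(Z')^2d\nu-V\|Z\|^2\quad\hbox{for }k=20,22.
\end{aligned}
$$

\begin{prop}\label{p:en}
Assume that $\ka$ and $|X|_{20}$ are small, that $|e|\la\le\ka$ and that $b^2\le3\ka$. Then $\cE_k\approx|X|_k^2$, $\cE_0=2h(1+O(\sqrt\ka))$, and
\begin{equation}\label{eq:E}
\frac d{ds}\cE_k+\frac b2\cE_k=\cT_k+O(|V_s|\cE_k)\quad\hbox{for }k=0,20,22.
\end{equation}
Here, for some continuous cubic form $\cC$ on $\cH^{20}$ that does not depend on $\ka$,
\begin{equation}\label{eq:T}
|\cT_0|+|\cT_{20}-\cC(X)|\lesssim(\sqrt\ka+|X|_{20})|X|_{20}^3\andf|\cT_{22}|\lesssim|X|_{20}\,\cE_{22}.
\end{equation}
\end{prop}

\begin{proof}
The equivalences follow from elliptic regularity, Poincar\'e's inequality and \eqref{eq:h}. By \eqref{eq:en} and \eqref{eq:ode}, we have
$$
3\ka+\frac{b_s}4+\frac{b^2}{16}=V+\frac K4-\frac h8\cdotp
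$$
Hence \eqref{eq:Z} becomes
$$
Z_s+\frac b4Z=Y,\qquad Y_s+\frac b4Y+(gL-V)Z=Q_k:=-\cR_k(f)-\Bigl(\frac98h+\frac34K\Bigr)Z.
$$
Using \eqref{eq:ibp}, we get \eqref{eq:E} for $k=20,22$, with
$$
\cT_k=2\langle Q_k,Y\rangle+\frac13\int w\,\bigl(g_s(Z')^2-2g'Z'Y\bigr)d\nu.
$$
As $|g_s|+\sqrt w\,|g'|\lesssim|X|_{20}$, Lemma \ref{l:com} gives $|\cT_k|\lesssim|X|_{20}|X|_k^2$. Moreover, $\cT_{20}$ is a smooth function of $(\ka,b,X)\in\R_+\times\R\times\cH^{20}$ that vanishes to third order at $X=0$. We let $\cC$ be its cubic part for $\ka=b=0$.

Likewise, \eqref{eq:z} implies that
$$
\Bigl(\frac d{ds}+\frac b2\Bigr)(\cE_0-h_3)=2\langle Q,\zeta\rangle-V_s\|z\|^2+O(|X|_{20}^4).
$$
Next, we differentiate \eqref{eq:h}. Using \eqref{eq:z}, $h_s=-bK$ and $2K=\|z_s\|^2+O(|X|_0^4)$, we find
$$
\frac d{ds}h_3=-2\langle Q,z_s\rangle+O(|X|_{20}^4).
$$
Since $\zeta-z_s=bz/4$, adding these two identities gives the bound for $\cT_0$.
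\end{proof}

\subsection{Averaging the cubic terms}

Here we take $\ka=0$. Let $\cS(s)$ be the group of the linear system $z_s=\zeta$, $\zeta_s=-Lz$, acting on the space $\cH^{20}_0$ of pairs with zero mean. It preserves
$$
\cE^0(X):=\|L^{10}\zeta\|^2+\langle L^{11}z,L^{10}z\rangle\approx|X|_{20}^2.
$$

\begin{lem}\label{l:av}
As $\ell\to\infty$, the averages $\cC_\ell(X):=\ell^{-1}\int_0^\ell\cC(\cS(s)X)\,ds$ converge, uniformly on compact subsets of $\cH^{20}_0$, to a cubic form $\bar\cC$ such that
$$
|\bar\cC(X)|\lesssim|X|_0\,\cE^0(X).
$$
\end{lem}

\begin{proof}
Let $0=\omega_0^2<\omega_1^2\le\cdots$ be the eigenvalues of $L$. If $X$ is a finite combination of eigenfunctions, then $\cC(\cS(s)X)$ is a trigonometric polynomial with frequencies $\pm\omega_i\pm\omega_j\pm\omega_l$, so $\cC_\ell(X)$ converges. Since the cubic forms $\cC_\ell$ are uniformly bounded, they converge uniformly on compact sets to a bounded cubic form $\bar\cC$.

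By Lemma \ref{l:eig}, there is $n_0$ such that, for all $i,j,l\ge n_0$,
$$
\omega_i+\omega_j-\omega_l=\omega_*\Bigl(i+j-l+\frac{11}4\Bigr)+O(n_0^{-1})\ne0.
$$
Split $X=X^\flat+X^\sharp$ into modes $n<n_0$ and $n\ge n_0$. By density, $\bar\cC(X^\sharp)=0$. Hence $|\bar\cC(X)|\lesssim|X^\flat|_{20}|X|_{20}^2$, and it remains to note that $|X^\flat|_{20}\lesssim|X|_0$.
\end{proof}

\section{Proving Theorems \ref{t:bounce} and \ref{t:instab}}\label{s:ex}

\subsection{Existence}

Consider data as in Theorem \ref{t:bounce}, and let $s=0$ at $t=0$. In order to treat negative times by time reversal, we allow either sign for $b(0)=\langle\theta_0,\theta_1\rangle$. As $z(0)=\Pi\theta_0$ is small, we have $h_0:=h(0)\ge0$, so $b(0)^2\le3\ka$ by \eqref{eq:en}. Since $X(0)=(\Pi\theta_0,\Pi\theta_1-\frac34b(0)\Pi\theta_0)$, it follows that
$$
h_0\approx\ep^2\andf|X(0)|_{22}\lesssim R\sqrt{h_0}.
$$
By the choice of $c_R$, both $\ka$ and $h_0/\ka$ may be taken as small as we wish in terms of $R$.

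Let $\la^*:=\ka/(2|e|)\in[1,\infty]$, and let $R_1\ge1$ be a constant depending only on $R$, to be fixed in Step 3. We consider the largest interval $[0,S)$ on which the solution of Proposition \ref{p:loc} exists and satisfies $\la\le\la^*$ and
\begin{equation}\label{eq:boot}
\frac12\le\frac{h\sqrt\la}{h_0}\le2,\qquad|X|_{20}\le R_1\sqrt h.
\end{equation}
On that interval, \eqref{eq:en} gives $h\le3\ka/2$ and $b^2\le3\ka$. Hence $|X|_{20}$ is small, and Proposition \ref{p:en} applies.

\subsubsection*{Step 1: The motion of the radius}
Let $\la_1:=(8h_0/\ka)^2\ll1$. If $\la\ge\la_1$, then $h\le\ka/4$, and \eqref{eq:en} yields
\begin{equation}\label{eq:b}
|b|\ge\sqrt{\ka/2}.
\end{equation}
If $\la\le\la_1$, then $h\ge\ka/16$. By \eqref{eq:z} and \eqref{eq:h}, we have
$$
\frac d{ds}\langle z,z_s\rangle=4K-2h+O(R_1^3\sqrt\ka\,h).
$$
Therefore, in the region $\la\le\la_1$,
$$
\frac d{ds}\Bigl(b-\frac14\langle z,z_s\rangle\Bigr)=\frac h2+e\la+O(R_1^3\sqrt\ka\,h)\ge\frac\ka{50}\cdotp
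$$
The differentiated quantity is bounded by $2\sqrt\ka$. So the solution cannot stay in that region for longer than $200/\sqrt\ka$.

The interval $[0,S)$ thus splits into at most three phases. In the first one, $b\le-\sqrt{\ka/2}$ and $\la$ decreases to $\la_1$. In the second one, which has length at most $200/\sqrt\ka$, we have $\la\le\la_1$. In the third one, $b\ge\sqrt{\ka/2}$ and $\la$ increases. If $b(0)>0$, only the last phase occurs. In the first and third phases, we have $ds=d\la/(b\la)$, so each of them contributes to $\int\sqrt h\,ds$ at most
$$
2\sqrt{h_0/\ka}\int_{\la_1}^\infty\la^{-5/4}d\la=\sqrt8.
$$
Since $V_s=\frac38e\la_s$, we conclude that, for a numerical constant $A$,
\begin{equation}\label{eq:A}
\int_0^S\sqrt h\,ds\le A\andf\int_0^S|V_s|\,ds\le A\ka.
\end{equation}

\subsubsection*{Step 2: The lowest and highest order estimates}
By \eqref{eq:E},
\begin{equation}\label{eq:log}
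\frac d{ds}\log\bigl(\sqrt\la\,\cE_k\bigr)=\frac{\cT_k}{\cE_k}+O(|V_s|).
\end{equation}
For $k=0$, \eqref{eq:T} and \eqref{eq:boot} give $|\cT_0|/\cE_0\lesssim R_1^4\sqrt\ka\,\sqrt h$. Hence, by \eqref{eq:A},
$$
h\sqrt\la=h_0\bigl(1+O(R_1^4\sqrt\ka)\bigr),
$$
which improves the first part of \eqref{eq:boot}. For $k=22$, we have $|\cT_{22}|/\cE_{22}\lesssim R_1\sqrt h$, and thus
\begin{equation}\label{eq:R2}
|X|_{22}\le R_2\sqrt h\with R_2:=CR\exp(CAR_1).
\end{equation}

\subsubsection*{Step 3: Closing the estimates}
Let $\cK$ be the set of $X\in\cH^{20}_0$ such that $|X|_{22}\le R_2$ and $\|\zeta\|^2+\langle Lz,z\rangle=2$, the latter being computed with $\ka=0$. It is compact in $\cH^{20}$. By Lemma \ref{l:av}, there are a constant $C_0$, \emph{independent of $R$, $R_1$ and $R_2$}, and a length $\ell=\ell(R_2)$ such that
$$
|\cC_\ell|\le(C_0-1)\cE^0\quad\hbox{on }\cK.
$$
We claim that, if $\ka$ is small enough in terms of $R_1$ and $R_2$, then
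\begin{equation}\label{eq:window}
\int_{s_0}^{s_0+\ell}\frac{\cT_{20}}{\cE_{20}}\,ds\le C_0\int_{s_0}^{s_0+\ell}\sqrt h\,ds\quad\hbox{whenever }[s_0,s_0+\ell]\subset[0,S).
\end{equation}
Otherwise, \eqref{eq:window} fails for a sequence of solutions with $\ka_n\to0$, at some times $s_n$. Since $|h_s|\le|b|h$, the ratio $h(s_n+\cdot)/h(s_n)$ tends to $1$ uniformly on $[0,\ell]$. The functions $X(s_n+\cdot)/\sqrt{h(s_n)}$ are bounded in $\cH^{22}$ by \eqref{eq:R2}, and their derivatives are bounded in $\cH^0$ by \eqref{eq:z}. Up to extraction, they converge in $C([0,\ell];\cH^{20})$. By \eqref{eq:z} and \eqref{eq:h}, the limit is $\cS(s)X_\infty$ for some $X_\infty\in\cK$. Owing to \eqref{eq:T}, the ratio of the two integrals in \eqref{eq:window} tends to $\cC_\ell(X_\infty)/\cE^0(X_\infty)\le C_0-1$. This is a contradiction.

For $s<S$, we now cut $[0,s]$ into intervals of length $\ell$ and one shorter interval. The latter contributes at most $C\ell R_1\sqrt\ka\le1$ to the integral of $\cT_{20}/\cE_{20}$. From \eqref{eq:A}, \eqref{eq:log} and \eqref{eq:window}, we deduce that
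$$
|X|_{20}^2\le C_1R^2\exp(C_0A)\,h
$$
with an absolute constant $C_1\geq1$. Choosing $R_1^2:=2C_1R^2\exp(C_0A)$ improves the second part of \eqref{eq:boot}.

By Proposition \ref{p:loc}, the interval can only end when $\la$ reaches $\la^*$ in the third phase. This happens at a finite $S$ if $e\ne0$, while $S=\infty$ if $e=0$. In particular, if $b(0)<0$, then $\la$ returns to $1$ with $b>0$. At its minimum, $b=0$, so $h\approx\ka$ by \eqref{eq:en}, and $\la\approx(h_0/\ka)^2\approx\ep^4/\ka^2$ by \eqref{eq:boot}.

\subsubsection*{Step 4: The final expansion}
If $e=0$, then $\la\to\infty$, $t\to\infty$ and $h\to0$ as $s\to\infty$. The solution is global, and $\la\dot\la^2=b^2\to2\ka$.

Let $e>0$. At $s=S$, we have $b>0$, $h\le2h_0$ and $\cF_{20}\lesssim R_1^2h_0$. For $s\ge S$, \eqref{eq:ode} shows that $b$ increases and that $h$ does not. Hence $b^2\ge2e\la$ by \eqref{eq:en}, and the remaining range of $s$ has length at most
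$$
\int_{\la^*}^\infty\frac{d\la}{\la\sqrt{2e\la}}=\frac2{\sqrt\ka}\cdotp
$$
On that range, \eqref{eq:F} gives $\frac d{ds}\cF_{20}\le C\cF_{20}^{3/2}$. Since $R_1\sqrt{h_0/\ka}$ is small, $\cF_{20}$ stays below $2\cF_{20}(S)$. Finally, $\dot\la^2=2e+2(\ka-h)/\la$ is bounded, so $\la$ is bounded on bounded intervals of $t$. By Proposition \ref{p:loc}, the solution is global, and $\dot\la\to\sqrt{2e}$.

In all cases, $f$ stays close to $1$ in $H^{21}$, whence $\|\vr\|_{L^\infty}\approx\la^{-3}$. This proves Theorem \ref{t:bounce}. \qed

\subsection{Convergence to the elastic bounce}

Let $\bar\la$ be as in Theorem \ref{t:instab}. Choose $t_0<T$ such that $\dot{\bar\la}(t_0)<0$ and $|e|\bar\la(t_0)\le\ka/2$. By scaling, we may assume that $\bar\la(t_0)=1$. Let $\varphi:=\Pi(a^2)/\|\Pi(a^2)\|$, and prescribe at time $t_0$ the data
$$
\theta^\ep=1,\qquad\d_t\theta^\ep=-\sqrt{2(\ka+e)-\ep^2}+\ep\varphi.
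$$
They have the same energy as $\bar\la$. For small $\ep$, they satisfy the assumptions of Theorem \ref{t:bounce} with an absolute constant $R$. This fixes the range of $\ka$, and gives global existence if $e\ge0$.

Fix a compact interval of $s$, containing the time that corresponds to $t_0$, on which $\bar\la$ is defined. On it, \eqref{eq:F} and a continuity argument give $\cF_k=O(\ep^2)$ for every $k$, while $\la_s=b\la$ and $b_s=e\la+O(\ep^2)$. Hence $\theta^\ep$ is defined and converges to $\bar\la$ in $C^\infty$, together with its time derivative, on every compact subset of $[0,T)$.

Let $t_1^\ep$ be the time at which $\la$ returns to $1$. There, $|X|_{22}=O(\ep)$ by \eqref{eq:R2}, and $b\to\sqrt{2(\ka+e)}$. The same argument shows that $(\theta^\ep,\d_t\theta^\ep)(t_1^\ep+t)$ converges in $\cH^{22}$ to $(\bar\la,\dot{\bar\la})(2T-t_0+t)$, locally uniformly on the lifespan of this expanding solution. Finally, by Step 1, the physical time $\int\la^{3/2}ds$ spent in the region $\la\le\delta$ is $O(\delta^{3/2}/\sqrt\ka)$ as soon as $\la_1\le\delta$. Hence $t_1^\ep\to2T-t_0$, which proves Theorem \ref{t:instab}. \qed

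\section{Proving Theorem \ref{t:unique}}\label{s:un}

We extend $w_\ka$ to $\R^3$ by requiring that $w_\ka+\phi_{\sigma_\ka}-\ka|y|^2/2$ be constant. With $m_\ka:=M_\ka/4\pi$, this means that
\begin{equation}\label{eq:wext}
w_\ka(r)=(r-1)\Bigl(\frac\ka2(r+1)-\frac{m_\ka}r\Bigr)\quad\hbox{for }r\ge1.
\end{equation}
We call a density \emph{$\ka$-admissible} if it is bounded and compactly supported, and has mass $M_\ka$, center of mass $0$ and second moment $I_\ka$.

\subsection{Two properties of the profiles}

\begin{prop}\label{p:static}
Let $\ka\ge0$ be small enough. If $\sigma$ is $\ka$-admissible and satisfies, for some $\mu\ge0$,
\begin{equation}\label{eq:static}
\nabla P(\sigma)+\sigma\nabla\phi_\sigma=\mu\sigma y
\end{equation}
in the sense of distributions, then $\sigma=\sigma_\ka$ and $\mu=\ka$.
\end{prop}

\begin{proof}
Testing \eqref{eq:static} with $y$ gives $U(\sigma)=-\mu I_\ka\le0$, so it suffices to prove that $\sigma=\sigma_\ka$. By \eqref{eq:static}, $P(\sigma)$ is Lipschitz. Hence $v:=\sigma^{1/3}$ is continuous, and $\nabla(v+\phi_\sigma)=\mu y$ on $\{v>0\}$. So $v$ is Lipschitz, and $-\Delta v\le v^3$ on $\{v>0\}$. On any union $O$ of components of that set, we deduce that
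\begin{equation}\label{eq:sob}
\|v\|_{L^6(O)}^2\lesssim\int_O|\nabla v|^2\le\int_Ov^4\le\Bigl(\int_O\sigma\Bigr)^{2/3}\|v\|_{L^6(O)}^2.
\end{equation}
In particular, the mass of each component is bounded below by an absolute constant.

Assume that the statement fails for some densities $\sigma^n$ with $\ka_n\to0$. By Lemma \ref{l:comp}, after translations and mass preserving dilations, $\sigma^n\to\sigma_0$ in $L^1\cap L^{4/3}$. The right-hand side of \eqref{eq:static} is now $\mu_n\sigma^n(y-y_n)$, and
$$
\mu_n\int\sigma^n|y-y_n|^2=-U(\sigma^n)\to0.
$$
Hence $\mu_n(1+|y_n|^2)\to0$. By \eqref{eq:sob}, $\sigma^n$ is bounded in $L^2$, so that the potentials converge uniformly. Thus
$$
\Psi_n:=-\phi_{\sigma^n}+\mu_n\bigl(|y|^2/2-y\cdot y_n\bigr)\longrightarrow-\phi_{\sigma_0}\quad\hbox{locally uniformly,}
$$
and the limit is radially decreasing.

On each component of $\{v_n>0\}$, the function $v_n-\Psi_n$ is constant. By the lower bound on its mass, each component contains a point of $B_1$ where $v_n\ge c>0$. For large $n$, it then contains the segment joining that point to the origin. So there is only one component, on which $v_n=\tilde v_n:=c_n+\Psi_n$. The sequence $c_n$ is bounded below since $v_n(0)>0$, and above since the mass is bounded. If $c$ is one of its limit points, the corresponding subsequence of $v_n$ converges locally uniformly to $(c-\phi_{\sigma_0})_+$. This forces $c-\phi_{\sigma_0}=w_0$. As $w_0<0$ outside the closed unit ball, $\sigma^n$ is eventually supported in $B_{3/2}$, and it is uniformly bounded. Hence $\tilde v_n\to w_0$ in $C^1_{loc}$, the set $\{\tilde v_n>0\}\cap B_3$ is star-shaped, and $\sigma^n=(\tilde v_n)_+^3$ in $B_3$. The first and second moments now converge. Therefore, the translations and dilations that we used tend to the identity, and we may undo them.

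Let $\psi_n:=\phi_{\sigma_{\ka_n}}-\phi_{\sigma^n}$. By the above, there are numbers $\alpha_n$ and $\beta_n$ such that
$$
-\Delta\psi_n=\sigma^n-\sigma_{\ka_n}=\Gamma_n\,(\psi_n+\alpha_n+\beta_n|y|^2),
$$
where $\Gamma_n$ is supported in $B_2$ and converges uniformly to $3(w_0)_+^2$. Divide by $\|\nabla\psi_n\|_{L^2}+|\alpha_n|+|\beta_n|\neq0$. By Rellich's theorem and the equation, a subsequence converges strongly to a nonzero triple $(\psi,\alpha,\beta)\in\dot H^1\times\R^2$ such that
$$
-\Delta\psi=3(w_0)_+^2(\psi+\alpha+\beta|y|^2),\qquad\int(1,y,|y|^2)\,\Delta\psi\,dy=0.
$$
The function $\Lambda:=w_0+y\cdot\nabla w_0$ is constant outside $B_1$, and
\begin{equation}\label{eq:Lambda}
-\Delta\Lambda=3(w_0)_+^2\Lambda=\div(y\sigma_0).
\end{equation}
Multiplying the equation of $\psi$ by $\Lambda$ gives $\int(\alpha+\beta|y|^2)\div(y\sigma_0)=0$, that is, $\beta=0$. Lemma \ref{l:coer} then yields $\psi=0$, whence $\alpha=0$. This is a contradiction.
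\end{proof}

\begin{prop}\label{p:min}
Let $\ka>0$ be small enough, and let $r_\ka:=2(m_\ka/\ka)^{1/3}$. There exists $\delta>0$ with the following property. If $\sigma\ne\sigma_\ka$ is $\ka$-admissible, is supported in $\overline{B_{r_\ka}}$, and is such that
$$
\psi:=\phi_{\sigma_\ka}-\phi_\sigma\andf m:=\int_{|y|\ge2}\sigma
$$
satisfy $\|\psi\|_{L^\infty}+m\le\delta$, then $U(\sigma)>U(\sigma_\ka)$.
\end{prop}

\begin{proof}
Since $\sigma$ and $\sigma_\ka$ have the same mass and second moment,
$$
U(\sigma)-U(\sigma_\ka)=\int j\,dy-\frac12\|\nabla\psi\|_{L^2}^2\with j:=\frac34\bigl(\sigma^{4/3}-\sigma_\ka^{4/3}\bigr)-w_\ka(\sigma-\sigma_\ka).
$$
Let $\tilde\psi$ be $\psi$ minus its mean for the weight $(w_0)_+^2$. In $B_2$, we have $\sigma_\ka=(w_\ka)_+^3$. Young's inequality $\frac34\sigma^{4/3}\ge(w_\ka+\tilde\psi)\sigma-\frac14(w_\ka+\tilde\psi)_+^4$ and Taylor's formula give there
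$$
j\ge\tilde\psi(\sigma-\sigma_\ka)-\Bigl(\frac32(w_0)_+^2+C(\ka+\delta)\Bigr)\tilde\psi^2.
$$
For $2\le|y|\le r_\ka$, \eqref{eq:wext} shows that $w_\ka\le-m_0/3$ if $\ka$ is small, whence $j\ge\tilde\psi\sigma+m_0\sigma/4$. As $\int\tilde\psi(\sigma-\sigma_\ka)=\|\nabla\psi\|_{L^2}^2$, we get, with the notation of Lemma \ref{l:coer},
$$
U(\sigma)-U(\sigma_\ka)\ge\frac12\mathcal Q(\psi)-C(\ka+\delta)\|\nabla\psi\|_{L^2}^2+\frac{m_0}4m.
$$
Since the moments of $\sigma-\sigma_\ka$ vanish, $|\int\nabla\chi_i\cdot\nabla\psi|\lesssim r_\ka^2m$. Lemma \ref{l:coer} thus gives $\mathcal Q(\psi)\ge c\|\nabla\psi\|_{L^2}^2-Cr_\ka^4m^2$. We conclude by taking $\ka$, and then $\delta$, small enough.
\end{proof}

\subsection{Uniqueness}

Let $(\vr,u)$ be as in Theorem \ref{t:unique}. If $M<M_*$, then \eqref{eq:HLS} bounds $\int\vr^{4/3}$, so that $\operatorname{diam}\Omega_t$ is bounded below by H\"older's inequality. This contradicts \eqref{eq:whole}. Hence $M=M_\ka$ with $\ka\ge0$, and we choose $M^*$ so that the above propositions apply. We fix the center of mass at the origin and use the variables of Subsection \ref{ss:resc}. Constants may now depend on the solution.

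\subsubsection*{Step 1: Basic bounds}
By \eqref{eq:whole}, we have $\la\approx\operatorname{diam}\Omega_t$. So the $\ka$-admissible densities $\sigma$ are uniformly bounded and supported in a fixed ball, and $\liminf_{t\to T}\la=0$. Since
$$
\frac12\frac{d^2}{dt^2}\la^2=\frac1\la\Bigl(\frac{b^2}2+K\Bigr)+e\ge e,
$$
$\la$ has a limit at $T$, which must be $0$. As $U(\sigma)$ is bounded, \eqref{eq:en} shows that $b$, $K$ and $\mu$ are bounded. \emph{We now reverse the direction of time.} Because $\la_s=b\la$, the collapse takes place as $s\to-\infty$.

If $\ka=0$, then $h\ge K$ by \eqref{eq:HLS}. From \eqref{eq:en}, we see that $e\ge0$ and that $b$ and $h$ tend to $0$ at $-\infty$. By \eqref{eq:ode}, $b\ge0$ and $h$ is nonincreasing. Hence $h=K=0$, and $\sigma=\sigma_0$ by the case of equality in \eqref{eq:HLS}. This is the desired conclusion. From now on, $\ka>0$.

\subsubsection*{Step 2: Compactness}
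We claim that
\begin{equation}\label{eq:claim}
\hbox{if }s_n\to-\infty\hbox{ and }\int_{s_n-1}^{s_n}K\,ds\to0,\ \hbox{ then }\sigma(s_n)\rightharpoonup\sigma_\ka\hbox{ and }b(s_n)^2\to2\ka.
\end{equation}
Up to extraction, $\sigma(s_n)$ converges weakly $*$ in $L^\infty$ to a $\ka$-admissible density $\sigma_\infty$, and $b(s_n)^2/2\to\mu_\infty\ge0$. By \eqref{eq:ode}, $\mu(s_n+\cdot)\to\mu_\infty$ in $L^1(-1,0)$. Let $W(s)$ be the square of the quadratic Wasserstein distance from $\sigma(s)$ to $\sigma_\infty$, divided by $2I_\ka$. As $\|\Xi_s\|^2=2K$, the function $W(s_n+\cdot)$ tends to $0$ uniformly on $[-1,0]$.

Fix $s$, and let $\mathsf T$ be the optimal map from $\sigma(s)$ to $\sigma_\infty$. It is the gradient of a Lipschitz convex function. Its distributional divergence dominates the trace of its pointwise derivative $\nabla\mathsf T\ge0$, and $\sigma=\sigma_\infty(\mathsf T)\det\nabla\mathsf T$ holds $\sigma$-almost everywhere \cite[Sec. 4]{McC}. Since $P(\sigma)\in C^1_c$, we get, with $d:=\det\nabla\mathsf T$,
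$$
\begin{aligned}
\int\nabla P(\sigma)\cdot(\mathsf T-y)&\le3\int P(\sigma)(1-d^{1/3})\\
&\le3\int P(\sigma)(d^{-1/3}-1)=\frac34\int\bigl(\sigma_\infty^{4/3}-\sigma^{4/3}\bigr).
\end{aligned}
$$
Next, $W(s')\le\frac12\|\Xi(s')-\mathsf T\circ\Xi(s)\|^2$ for all $s'$, with equality at $s'=s$. Taking second differences, we deduce that, in the sense of distributions,
$$
W_{ss}\le2K+\langle\Xi_{ss},\Xi-\mathsf T\circ\Xi\rangle.
$$
By \eqref{eq:Xi} and Step 1, $\Xi_{ss}+\nabla\sigma^{1/3}\circ\Xi$ is bounded in $L^2$. Hence
$$
W_{ss}+\frac3{4I_\ka}\int\bigl(\sigma^{4/3}-\sigma_\infty^{4/3}\bigr)dy\le2K+C\sqrt W.
$$
Testing with $\chi(\cdot-s_n)$, where $0\le\chi\in C_c^\infty(-1,0)$, gives
$$
\limsup_n\iint\chi(s)\,\sigma(s_n+s)^{4/3}dy\,ds\le\iint\chi(s)\,\sigma_\infty^{4/3}dy\,ds.
$$
So the weak convergence of $\sigma(s_n+\cdot)$ to $\sigma_\infty$ is strong in $L^{4/3}_{loc}((-1,0)\times\R^3)$.

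Now take the scalar product of \eqref{eq:Xi} with $\chi(\cdot-s_n)\varphi(\Xi)$, for a test vector field $\varphi$, and integrate in $s$. After an integration by parts, the terms containing $\Xi_{ss}$ and $\Xi_s$ tend to $0$. We conclude that $(\sigma_\infty,\mu_\infty)$ solves \eqref{eq:static}, and Proposition \ref{p:static} gives \eqref{eq:claim}.

\subsubsection*{Step 3: Convergence to the profile}
By \eqref{eq:claim} and \eqref{eq:ode}, there is $c>0$ such that, for $s$ close enough to $-\infty$,
$$
|b(s)|\le\sqrt\ka\ \Longrightarrow\ b(s-1)\le b(s)-c,\qquad\hbox{and}\qquad b_s\ge-\sqrt\ka/4.
$$
If $b(s_0)\le\sqrt\ka$ for such an $s_0$, it follows that $b(s_0-n)\le-\frac34\sqrt\ka$ for all large integers $n$. Then $b<0$ near $-\infty$, which contradicts $\la\to0$. Hence $b>\sqrt\ka$ near $-\infty$.

Consequently, $\la$ is integrable at $-\infty$, and so is $K=b_s-e\la$. We can then apply \eqref{eq:claim} to any sequence. As $s\to-\infty$, we obtain
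$$
\sigma(s)\rightharpoonup\sigma_\ka,\qquad b^2\to2\ka,\qquad h\to0.
$$
Since $h_s=-bK$, this implies that
\begin{equation}\label{eq:hneg}
h\le0\quad\hbox{near }-\infty.
\end{equation}
Moreover, $\phi_\sigma$ and $\nabla\phi_\sigma$ converge uniformly, and $\liminf U(\sigma)\ge U(\sigma_\ka)$. Hence $K\to0$ and $\mu\to\ka$.

\subsubsection*{Step 4: Controlling the support}
The function $r(s):=\max|\Xi(s)|$ is bounded. Let us show that $r\le r_\ka$ near $-\infty$. Otherwise, fix a small $\alpha>0$, and pick $s_1$ close to $-\infty$ with $r(s_1)>r_\ka$. The function $r(s)-\alpha\sqrt{1+(s-s_1)^2}$ has its maximum at some $s_2$ with $|s_2-s_1|\le C/\alpha$ and $r(s_2)>r_\ka$.

Consider a particle located at $r(s_2)\mathbf n$ at time $s_2$, with $|\mathbf n|=1$, and let $\xi(s)$ be its coordinate along $\mathbf n$. Since $\xi\le r$ with equality at $s_2$, we have $|\xi_s|\le\alpha$ and $\xi_{ss}\le\alpha$ at that time. The particle is on the boundary and $\mathbf n$ is the outer normal, so $\mathbf n\cdot\nabla\sigma^{1/3}\le0$. Thus \eqref{eq:Xi} gives
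$$
C\alpha\ge\xi_{ss}+\frac b2\xi_s\ge\ka r_\ka-\frac{m_\ka}{r_\ka^2}-o(1)=\frac78\ka r_\ka-o(1)\quad\hbox{as }s_1\to-\infty.
$$
This is impossible if $\alpha$ is small.

\subsubsection*{Step 5: Conclusion}
Proposition \ref{p:min} now applies near $-\infty$. Together with \eqref{eq:hneg}, it shows that $K=0$ and $\sigma=\sigma_\ka$ there. If this holds up to some time $s_0$, then Proposition \ref{p:min} still applies near $s_0$, by continuity. It gives $0\le K\le h$, so $|h_s|\le|b|h$, and Gronwall's lemma propagates $h=0$ beyond $s_0$. Hence $K=0$ and $\sigma=\sigma_\ka$ for all times. This means that $u=\dot\la x/\la$ and $\mu=\ka$, so the solution is given by \eqref{eq:GW}. \qed

\section*{Appendix}

We start with the two lemmas that were used for radial solutions.

\begin{alem}\label{l:hardy}
For every integer $k\ge0$, the operator $D=a^{-1}\d_a$ maps $H^{k+2}$ continuously to $H^k$.
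\end{alem}

\begin{proof}
Only the neighborhoods of $a=0$ and $a=1$ matter. There, the norm of $H^k$ is equivalent to that of radial functions on a ball of $\R^d$. The radial variable is $\rho=a$ with $d=5$ in the first case, and $\rho=\sqrt{1-a^2}$ with $d=8$ in the second one. In both cases, $D=\pm\rho^{-1}\d_\rho$, and
$$
\rho^{-1}\d_\rho z(\rho)=\int_0^1(\Delta_{\R^d}z)(\tau\rho)\,\tau^{d-1}d\tau.
$$
The dilation by $\tau\le1$ has norm at most $\tau^{-d/2}$ on $H^k$ of the ball, and $\tau^{d/2-1}$ is integrable.
\end{proof}

\begin{alem}\label{l:eig}
For $\ka=0$, there is $\omega_*>0$ such that the eigenvalues $\omega_n^2$, $n\ge0$, of $L$ satisfy $\omega_n=\omega_*(n+11/4)+O(1/n)$.
\end{alem}

\begin{proof}
Let $\vartheta:=c\int_0^a\sqrt{3/w}$, where $c$ is such that $\vartheta(1)=\pi/2$. Near $\vartheta=0$, $a$ is a smooth odd function of $\vartheta$. Near $\vartheta=\pi/2$, $\sqrt{1-a^2}$ is a smooth odd function of $\pi/2-\vartheta$. Both have nonzero derivative. As $d\nu$ is proportional to $a^4w^{7/2}d\vartheta$, we get
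$$
\langle Lz,z\rangle=c^2\int(\d_\vartheta z)^2d\nu\andf d\nu=\exp(2\gamma)\sin^4\!\vartheta\,\cos^7\!\vartheta\,d\vartheta,
$$
where $\gamma$ is smooth and even at both ends. Let us now use $\sin\vartheta$, instead of $a$, as the norm of the first component on $\bS^{12}$. Then $\gamma$ is smooth on $\bS^{12}$, and multiplication by $\exp\gamma$ makes $L$ unitarily equivalent to
$$
c^2\bigl(-\Delta+\Delta\gamma+|\nabla\gamma|^2\bigr)
$$
acting on functions of $\vartheta$. On these functions, the eigenvalues of $-\Delta$ are $2n(2n+11)$, and they are simple: the eigenfunctions are the Jacobi polynomials of degree $n$ in $\sin^2\!\vartheta$. The potential being bounded, the min-max principle gives $\omega_n^2=c^2(2n+11/2)^2+O(1)$.
\end{proof}

The last two lemmas are standard compactness and nondegeneracy properties of the optimizers of \eqref{eq:HLS}. We include the proofs for completeness.

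\begin{alem}\label{l:comp}
Let $\sigma^n\ge0$ belong to $L^1\cap L^{4/3}$, with masses tending to $M_*$ and $U(\sigma^n)\le0$. Up to extraction, translations and mass preserving dilations, $\sigma^n\to\sigma_0$ in $L^1\cap L^{4/3}$.
\end{alem}

\begin{proof}
Dilate so that $\int(\sigma^n)^{4/3}=\int\sigma_0^{4/3}$, and let $M_n(r)$ be the largest mass of $\sigma^n$ in a ball of radius $r$. Apply \eqref{eq:HLS} to $\sigma^n1_{x+B_r}$, integrate in $x$ and divide by $|B_r|$. Since $|(y+B_r)\cap(y'+B_r)|\ge|B_r|(1-C|y-y'|/r)$, we obtain
$$
\frac34\int(\sigma^n)^{4/3}\le\frac12\int|\nabla\phi_{\sigma^n}|^2\le\frac34\Bigl(\frac{M_n(r)}{M_*}\Bigr)^{2/3}\int(\sigma^n)^{4/3}+\frac Cr\cdotp
$$
Hence $M_n(r)\ge M_*-C/r$. Two balls that each carry more than half of the mass must meet, so the sequence is tight after translation. Any weak limit $\sigma$ in $L^{4/3}$ thus has mass $M_*$. As $4/3>6/5$, the gravitational energies converge, whence $U(\sigma)\le0$. By \eqref{eq:HLS}, $\sigma$ is an optimizer and the $L^{4/3}$ norms converge. The convergence is therefore strong, and $\sigma$ is a translate of $\sigma_0$.
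\end{proof}

\begin{alem}\label{l:coer}
Let $\chi_0,\dots,\chi_3\in C_c^\infty(\R^3)$ coincide on $B_2$ with $|y|^2,y_1,y_2,y_3$, and let
$$
\mathcal Q(\psi):=\|\nabla\psi\|_{L^2}^2-\mathcal B(\psi)\with\mathcal B(\psi):=3\min_{c\in\R}\int(w_0)_+^2(\psi-c)^2.
$$
Then, for all $\psi\in\dot H^1(\R^3)$,
$$
\|\nabla\psi\|_{L^2}^2\lesssim\mathcal Q(\psi)+\sum_{i=0}^3\Bigl(\int\nabla\chi_i\cdot\nabla\psi\Bigr)^2.
$$
\end{alem}

\begin{proof}
By \eqref{eq:HLS}, $\sigma_0$ minimizes $U$ at fixed mass. The second variation gives $\|F\|_{\dot H^{-1}}^2\le\frac13\int F^2w_0^{-2}$ for $F\in C_c(B_1)$ with zero mean and, by density, for all $F\in L^2(B_1,w_0^{-2}dy)$ with zero mean. Taking $F=3(w_0)_+^2(\psi-c)$ with the optimal $c$, we get
$$
\mathcal B(\psi)=\int F\psi\le\mathcal B(\psi)^{1/2}\|\nabla\psi\|_{L^2}.
$$
Thus $\mathcal Q\ge0$. As $\mathcal B$ is compact, it suffices to check that the four linear forms separate the kernel of $\mathcal Q$.

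An element of the kernel solves $-\Delta\psi=3(w_0)_+^2(\psi-c)$. By uniqueness for the radial ODE, the radial part of $\psi-c$ is a multiple of the function $\Lambda$ of \eqref{eq:Lambda}. Next, $-w_0'$ is a positive solution on $(0,\infty)$ of the equation for spherical harmonics of degree one. Hence a component $\psi_l(r)$ of degree $l\ge1$ satisfies
$$
\int_0^\infty\Bigl(r^2(w_0')^2\bigl((\psi_l/w_0')'\bigr)^2+\bigl(l(l+1)-2\bigr)\psi_l^2\Bigr)dr=0.
$$
Therefore $-\Delta\psi=\div((\alpha y+\beta)\sigma_0)$ for some $\alpha\in\R$ and $\beta\in\R^3$. The four linear forms take the values $-2\alpha I_0$ and $-\beta_iM_*$, so they vanish only if $\psi=0$.
\end{proof}

\end{document}
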